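\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\uh}{\mathbb{H}}
\newcommand{\ov}{\overline}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\hmin}{h_{\mathrm{min}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
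\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\KS}{KS}

\begin{document}

\title{The Minimum of the Faltings Height of K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deligne found the minimum $\hmin$ of the stable Faltings height of elliptic curves, and L\"obrich showed that it is isolated. We prove the analogues of both results for K3 surfaces, whose height is defined by means of the Kuga--Satake variety. Among all K3 surfaces over $\Qb$, the singular K3 surface of discriminant $3$ is the only one of least height. This height is $2\hmin$, and we determine the gap above it exactly. The result holds for Hodge lattices of K3 type of any rank. In particular, a Kuga--Satake variety of any dimension $g$ has Faltings height at least $g\hmin$, with equality only for the $g$-th power of the elliptic curve with $j$-invariant $0$.
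\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $h_F$ denote the stable Faltings height \cite{fal} of abelian varieties over $\Qb\subset\C$, in Deligne's normalization. For elliptic curves its smallest values are known. Write $E_0$ and $E_1$ for the curves with $j$-invariants $0$ and $1$.

\begin{theorem}[Deligne; Burgos Gil, Menares and Rivera-Letelier]\label{ell}
The minimum of $h_F$ on elliptic curves is
\begin{equation*}
\hmin=h_F(E_0)=-0.74875248\dots,
\end{equation*}
and every elliptic curve $E\not\cong E_0$ satisfies $h_F(E)\geq h_1:=h_F(E_1)=-0.74862817\dots$.
\end{theorem}

The minimum was found in \cite{del}. L\"obrich \cite{lob} proved that it is isolated and met the value $h_1$ in numerical experiments. That $h_1$ is the second minimum was shown independently in \cite{bmr}; see \cite{bmqs} for recent work on the essential minimum. All of this rests on the expression of $h_F$ through the modular discriminant. In dimension $g$ there is Bost's inequality $h_F(A)\geq-\frac g2\log2\pi=-0.918\ldots g$ (see \cite{gr}, Corollaire 8.4), and Bost, Mestre and Moret-Bailly \cite{bmm} computed heights in genus $2$ with Igusa's cusp form of weight $10$. These results neither locate a minimum nor show that one exists.

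In this article we solve the problem for K3 surfaces. A polarized K3 surface $X$ over $\Qb$ has a Kuga--Satake abelian variety $\KS(X)$ of dimension $2^{19}$, which is again defined over $\Qb$ \cite{delk3,andre}. We call
\begin{equation*}
h(X):=\frac{2\,h_F(\KS(X))}{\dim\KS(X)}
\end{equation*}
the \emph{Faltings height of $X$}. It does not depend on the polarization. It is the height of the period point with respect to the Hodge line $H^{2,0}$, and for an abelian surface the same recipe returns the usual Faltings height (see Sections 2 and 3). Let $X_3$ be the unique K3 surface of Picard number $20$ and discriminant $3$ \cite{si}.

\begin{theorem}\label{k3}
We have $h(X_3)=2\hmin=-1.497504\dots$, and every other K3 surface $X$ over $\Qb$ satisfies
\begin{equation*}
h(X)\geq\hmin+h_1=-1.497380\dots.
\end{equation*}
This bound is attained. If $X$ has Picard number at most $17$, then $h(X)>-1.497$.
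\end{theorem}

Theorem \ref{k3} concerns infinitely many moduli spaces of dimension $19$ at once. The number $19$ plays no role in it. Let $T$ be an even lattice of signature $(n,2)$ with an oriented negative definite plane $z\subset T_\R$. Suppose that its Kuga--Satake variety $A_T$ is defined over $\Qb$, and put $h(T)=2h_F(A_T)/\dim A_T$. We call $(T,z)$ \emph{transcendental} if no nonzero vector of $T$ is orthogonal to $z$. We write $U$ for the hyperbolic plane and call $T$ \emph{split} if $T_\Q$ embeds isometrically into $(U\oplus U)_\Q$. A split lattice has $n\leq2$. Our main result is the following.

\begin{theorem}\label{main}
Let $(T,z)$ be transcendental of signature $(n,2)$, with $n\geq0$ arbitrary, and let $A_T$ be defined over $\Qb$.
\begin{itemize}
\item[(i)] If $T$ is not split, then $h(T)>-1.497$.
\item[(ii)] If $T$ is split, then there are elliptic curves $E,E'$ over $\Qb$ such that $A_T$ is isogenous to a power of $E\times E'$ and $h(T)\geq h_F(E)+h_F(E')$.
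\item[(iii)] We have $h(T)\geq\hmin+h_1$, unless $T\cong A_2(-1)$. In that case $A_T\cong E_0^2$.
\end{itemize}
\end{theorem}

Thus the elliptic minimum governs an infinite family of abelian varieties of unbounded dimension.

\begin{corollary}\label{ks}
Let $A$ be an abelian variety of dimension $g$ over $\Qb$ which is either the Kuga--Satake variety of an even lattice of signature $(n,2)$ or an abelian surface. Then
\begin{equation*}
A\cong E_0^g\qquad\text{or}\qquad h_F(A)\geq g\hmin+\tfrac g2(h_1-\hmin).
\end{equation*}
\end{corollary}

In Section 2 we reduce to maximal lattices. In Section 3 we obtain one lower bound for the height from every holomorphic Borcherds product, using the integral theory of Howard and Madapusi Pera \cite{hm}. So far this is the method of small sections used in \cite{bmr}. The difficulty is to control such sections uniformly in the lattice.

In Section 4 we therefore use all Borcherds products simultaneously. The resulting inequalities produce a non-holomorphic modular form whose constant term contains the height, with a negative sign, and whose other terms are non-negative. It is modeled on Kudla's generating series of arithmetic divisors \cite{kud}. Its weight forces a positive combination of its components to vanish at $\tau=i$, which expresses $2h(T)+\log4\pi+\gamma$ as a sum of non-negative terms; here $\gamma$ is Euler's constant. Poisson summation then shows that this sum cannot be small unless both the rank and the discriminant of $T$ are small. In Section 5 we see that only five non-split lattices escape the argument. They are treated in Section 6 with three modular forms of Gritsenko.

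Two earlier works are close to Section 4. Ehlen and Sankaran \cite{es} compared Kudla's Green functions with regularized theta lifts by inverting the lowering operator, and we borrow this device. Shankar, Shankar, Tang and Tayou \cite{sstt} intersected the period point of a fixed K3 surface with special divisors in order to study its reductions.

It is natural to ask whether $h_F(A)\geq g\hmin$ holds for every abelian variety of dimension $g$. Our method needs special divisors and does not answer this for $g\geq3$.

\section{Definitions and Preliminaries}

If $A$ has dimension $g$ and semistable reduction over a number field, then $h_F(A)$ is the normalized Arakelov degree of the module of invariant $g$-forms on its N\'eron model, for the norms $\|\alpha\|^2=(2\pi)^{-g}|\int\alpha\wedge\ov\alpha|$. It is additive on products, and $h_F(A^\vee)=h_F(A)$ \cite{ray}. We write $\tau=u+iv$ for a point of the upper half-plane $\uh$, put $e(x)=e^{2\pi ix}$ and $q=e(\tau)$, and let $\cF$ be the standard closed fundamental domain of $\SL_2(\Z)$.

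A \emph{lattice} is a free $\Z$-module $V$ of finite rank with a quadratic form $Q:V\to\Z$. The bilinear form $[x,y]=Q(x+y)-Q(x)-Q(y)$ is then even. If it is non-degenerate, $V^\vee$ denotes the dual lattice and $D=[V^\vee:V]$ the \emph{discriminant}. We call $V$ \emph{maximal} if $Q$ is not integral on any larger lattice in $V_\Q$. We abbreviate $V\oplus V$ to $2V$.

\begin{definition}
Let $V$ be a lattice with Clifford algebra $C(V)$, and let $z\subset V_\R$ be a plane with an oriented orthogonal basis $e_1,e_2$ such that $Q(e_1)=Q(e_2)=-1$. The \emph{Kuga--Satake torus} is
\begin{equation*}
A_V:=C(V)_\R/C(V),
\end{equation*}
with the complex structure given by left multiplication by $e_1e_2$. If $A_V$ is an abelian variety defined over $\Qb$, we put $h(V):=2h_F(A_V)/\dim A_V$.
\end{definition}

In signature $(n,2)$ the torus $A_V$ is always an abelian variety \cite{delk3}. Recall that abelian subvarieties, quotients and homomorphisms of abelian varieties over $\Qb$ are the same over $\Qb$ and over $\C$. We need the following inequality of R\'emond \cite{rem} and include the short argument.

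\begin{lemma}\label{super}
If $B$ is an abelian subvariety of $A$, then $h_F(A)\geq h_F(B)+h_F(A/B)$.
\end{lemma}

\begin{proof}
Choose a complement $B'$ of $B$ up to isogeny. The second projection identifies the kernels of $B\times B'\to A$ and $B'\to A/B$. Work over a number field of degree $d$ over which everything is defined and semistable. Let $\cG_1,\cG_2$ be the kernels of these two isogenies on the connected N\'eron models, and write $\Omega_{\cG}$ for the module of invariant differentials of $\cG$. By \cite{fal}, Lemma 5,
\begin{equation*}
h_F(A)-h_F(B)-h_F(A/B)=\tfrac1d\left(\log\#\Omega_{\cG_2}-\log\#\Omega_{\cG_1}\right).
\end{equation*}
Complete at a prime and replace $\cG_1,\cG_2$ by their finite parts. The projection $\cG_1\to\cG_2$ is generically injective. Let $\cG'$ be the closure of its generic image. Then $\#\Omega_{\cG_1}\leq\#\Omega_{\cG'}$, because $\cG_1\to\cG'$ is generically an isomorphism (\cite{far}, Corollaire 3), and $\Omega_{\cG'}$ is a quotient of $\Omega_{\cG_2}$.
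\end{proof}

The next proposition describes how the height depends on the lattice. Its statements on heights apply as soon as one of the tori involved is an abelian variety over $\Qb$.

\begin{proposition}\label{basic}
\begin{itemize}
\item[(i)] If $T\subset V$ is primitive and $z\subset T_\R$, then $A_V$ is a power of $A_T$ and $h(V)=h(T)$.
\item[(ii)] If $T\subset T'$ has finite index, then $A_T$ and $A_{T'}$ are isogenous and $h(T)\geq h(T')$.
\item[(iii)] Let $B$ be an abelian surface and $V=\bigwedge^2H_1(B,\Z)$, with the sign of the intersection form chosen so that the period plane $z$ is negative. For a suitable orientation of $z$ we have $A_V\cong(B\times B^\vee)^8$ and $h(V)=h_F(B)$.
\item[(iv)] If $T$ embeds primitively into $2U$, then $(T,z)$ embeds primitively into the pair $(V,z)$ of \textup{(iii)} for a product $B=E\times E'$ of elliptic curves. In particular $h(T)=h_F(E)+h_F(E')$.
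\end{itemize}
\end{proposition}

\begin{proof}
(i) Extending a basis of $T$ to a basis of $V$ shows that $C(V)$ is a free left $C(T)$-module. This remains true if $V$ is degenerate.

(ii) We may assume that $T'/T$ is cyclic, so that $T=\ell^{-1}(\Z)$ for a linear form $\ell:T'\to\Q$. Adjoin a vector $e$ with $Q(e)=0$ and $[e,T']=0$, and put
\begin{equation*}
V=\{x+(\ell(x)+m)e:\ x\in T',\ m\in\Z\}\subset T_\Q\oplus\Q e.
\end{equation*}
Then $T=V\cap T_\Q$ is primitive in $V$, so $A_V\cong A_T^2$. On the other hand $V/\Z e=T'$, and both $C(V)e$ and $C(V)/C(V)e$ are isomorphic to $C(T')$ as left $C(V)$-modules. This gives an exact sequence $0\to A_{T'}\to A_T^2\to A_{T'}\to0$, and Lemma \ref{super} applies. The isogeny comes from $C(T)\subset C(T')$.

(iii) This is an integral form of a result of Morrison \cite{mor}. Put $\Lambda=H_1(B,\Z)$. An element of $V$ maps $\Lambda^\vee$ to $\Lambda$ by contraction, and $\Lambda$ to $\bigwedge^3\Lambda=\Lambda^\vee$ by the exterior product. With suitable signs this is the spin representation $C(V)\cong\End(\Lambda\oplus\Lambda^\vee)$, which identifies the spin group of $V_\R$ with $\SL(\Lambda_\R)$. The complex structure of $B$ acts by $-1$ on $z$ and by $1$ on $z^\perp$, as does $e_1e_2$. Hence the two agree for one orientation of $z$. Finally $C(V)\cong(\Lambda\oplus\Lambda^\vee)^8$ as a left module.

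(iv) Write $2U=\Z^2\otimes\Z^2$. The group $\SL_2(\R)^2$ is transitive on negative planes, so $z$ is the period plane of a primitive sublattice $H_1(E,\Z)\otimes H_1(E',\Z)$ of $\bigwedge^2H_1(E\times E',\Z)$. Passing to the complex conjugate curves reverses the orientation. Now apply (i) and (iii).
\end{proof}

For a K3 surface $X$ we equip $H^2(X,\Z)$ with the negative of the cup product. The variety $\KS(X)$ is built from the even Clifford algebra of the primitive cohomology $V$. Since $V$ contains a vector with $Q=1$, the even and odd parts of $C(V)$ are isomorphic and $A_V\cong\KS(X)^2$. By Proposition \ref{basic} (i) we get
\begin{equation}\label{hX}
h(X)=h(T_X),
\end{equation}
where $T_X$ is the transcendental lattice.

\section{An Estimate between the Height and the Theta Lift}

Throughout Sections 3 and 4, $L$ is a maximal lattice of signature $(n,2)$ which is not split. Every binary lattice embeds primitively into $2U$, so $n\geq1$. Moreover $L$ is anisotropic if $n=1$, and contains no isotropic plane if $n=2$. We put $\kappa=1+\frac n2$.

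Let $M$ be the $\mathrm{GSpin}$ Shimura variety of $L$ over $\Q$ and $\cM$ its normal flat model over $\Z$ (see \cite{aghm}, \S4, and \cite{hm}). By our assumptions the Baily--Borel boundary of $M$ is empty or has codimension at least $2$. The stack $\cM$ carries the Kuga--Satake abelian scheme $\cA$, of relative dimension $g=2^{n+1}$, and the line bundle $\omega$ of modular forms of weight one.

A complex point $x$ of $M$ determines a lattice $L_x$ in the genus of $L$, an identification $L_x^\vee/L_x=L^\vee/L$ and a negative plane $z_x\subset L_{x,\R}$. The fiber of $\omega$ is one of the two isotropic lines in $z_{x,\C}$. For $\lambda\in L_{x,\R}$ with projection $\lambda_-$ to $z_x$ we put
\begin{equation*}
R(\lambda)=-Q(\lambda_-)\geq0,\qquad|\lambda|^2=2Q(\lambda)+4R(\lambda).
\end{equation*}
Then $|\cdot|$ is a Euclidean norm, for which $L_x$ has covolume $\sqrt D$. For $m>0$ and $\mu\in L^\vee/L$, the \emph{special divisor} $Z(m,\mu)$ is supported on the points $x$ for which some $\lambda\in L_x+\mu$ has $Q(\lambda)=m$ and $R(\lambda)=0$. It is the generic fiber of an effective Cartier divisor $\mathcal Z(m,\mu)$ on $\cM$.

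Let $\rho_L$ be the Weil representation on $\C[L^\vee/L]$. Siegel's theta function, with components
\begin{equation*}
\Theta_\mu(\tau,x)=v\sum_{\lambda\in L_x+\mu}e^{-4\pi vR(\lambda)}q^{Q(\lambda)},
\end{equation*}
transforms with weight $\kappa-2$ under $\rho_L$. Let $M^!$ be the space of weakly holomorphic forms $f$ of weight $2-\kappa$ for the dual of $\rho_L$, written $f_\mu=\sum_mc(m,\mu)q^m$. These spaces, and the spaces of cusp forms, have bases with integral coefficients \cite{mcg}. We call $f$ \emph{effective} if its coefficients are real and $c(-m,\mu)\geq0$ for all $m>0$. Let $Z(f)$ be the union of the $Z(m,\mu)$ with $c(-m,\mu)\neq0$. For $x\notin Z(f)$, the theta lift of Borcherds \cite{bor98} is
\begin{equation*}
\Phi(x,f)=\lim_{Y\to\infty}\left(\int_{\cF\cap\{v\leq Y\}}\sum_\mu f_\mu(\tau)\Theta_\mu(\tau,x)\frac{du\,dv}{v^2}-c(0,0)\log Y\right).
\end{equation*}

\begin{proposition}[\cite{hm}, Theorem A]\label{hmp}
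Let $f\in M^!$ have integral coefficients. After $f$ is replaced by a positive integer multiple, there is a rational section $\psi$ of $\omega^{c(0,0)}$ on $\cM$ with divisor $\sum_{m>0,\mu}c(-m,\mu)\mathcal Z(m,\mu)$ such that
\begin{equation*}
-2\log\|\psi(x)\|=\Phi(x,f)-c(0,0)(\log4\pi+\gamma),
\end{equation*}
where $\omega$ has the metric $\|w\|^2=|[w,\ov w]|$.
\end{proposition}

In \cite{hm} the constant $4\pi e^\gamma$ is absorbed into the metric.

Now let $z\subset L_\R$ be such that $A_L$ is defined over $\Qb$. The Kuga--Satake morphism from $M$ to a Siegel moduli space is finite, so the point $x$ given by $(L,z)$ lies in $M(\Qb)$. We write $\langle\,\cdot\,\rangle$ for the mean over the Galois conjugates of $x$, and we put
\begin{equation*}
H:=2h(L)+\log4\pi+\gamma.
\end{equation*}

\begin{proposition}\label{lift}
If $f\in M^!$ is effective and $x\notin Z(f)$, then $c(0,0)H\geq\langle\Phi(x,f)\rangle$.
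\end{proposition}

Before the proof we compare $\omega$ with the Hodge bundles of $\cA$ and its dual.

\begin{lemma}\label{hodge}
There is an isomorphism $\omega^g\cong\det\Omega_{\cA}\otimes\det\Omega_{\cA^\vee}$ on $\cM$ which is an isometry for the Faltings metrics on the right.
\end{lemma}

\begin{proof}
Let $\cH$ be the de Rham homology of $\cA$, so that $F^0\cH=\Omega_{\cA^\vee}$ and $\cH/F^0\cH=\Lie\cA$. On the generic fiber, and over every prime at which $L$ is self-dual, $\omega$ acts on $\cH$ by Clifford multiplication and $F^0\cH=\omega\cH$ (\cite{aghm}, \S\S4.1--4.3). A local generator $w$ is a primitive isotropic vector of a non-degenerate quadratic bundle. Hence $w^2=0$ and locally $ww'+w'w=1$ for some $w'$, so the kernel and the image of $w$ coincide. We get $\omega\otimes\Lie\cA\cong\Omega_{\cA^\vee}$, and we take determinants.

Over any other prime $p$, the model $\cM$ is defined as the normalization in $M$ of the model attached to a lattice which is self-dual at $p$ and contains $L$ primitively. The bundle $\omega$ is pulled back from there, and the larger Kuga--Satake scheme pulls back to a power of $\cA$ (\cite{aghm}, \S4.4). So a power of our isomorphism extends to an isomorphism over $p$. By normality the isomorphism itself does.

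At a complex point identify $\Lie\cA$ with $\ov{F^0\cH}$, and normalize the absolute value on $\det\cH$ by the integral homology. The Faltings metrics on $\det\Lie\cA$ and on $\det\Omega_{\cA^\vee}$ are then both given by $\|\xi\|^2=(2\pi)^g|\xi\wedge\ov\xi|$; for the second one use $H_1(A,\Z)=2\pi i\,H^1(A^\vee,\Z)$. The operator $w+\ov w$ has square $[w,\ov w]$, so its determinant has absolute value $|[w,\ov w]|^g$. For $\xi\in\det\Lie\cA$ it maps $\xi\wedge\ov\xi$ to $w\xi\wedge\ov{w\xi}$. This proves the isometry.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
The effective forms whose principal part is supported within that of $f$ form a rational polyhedral cone. So we may assume that $f$ is as in Proposition \ref{hmp}. Then $\psi$ is regular on $\cM$ and does not vanish at $x$. Put $c=c(0,0)$ and $\mathcal B=(\cA\times\cA^\vee)^4$. By Lemma \ref{hodge}, $s=\psi^{4g}$ is a section of $(\det\Omega_{\mathcal B})^c$. We claim that $s(x)$ is integral for the N\'eron model at every finite place, including those of bad reduction.

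Fix a prime $p$. Give $\mathcal B$ a principal polarization by Zarhin's trick, and pass to a cover $M'$ of $M$ of neat level prime to $p$. Let $\cS\subset\ov\cS$ be the normalizations in $M'$ of the corresponding Siegel moduli space over $\Z_{(p)}$ and of a Faltings--Chai compactification of it. A point of $M(\Qb_p)$ at which $\cA$ has good reduction extends to $\cM$, because $\cM_{\Z_{(p)}}$ is finite over a moduli stack of polarized abelian varieties. So $s$ is integral at all $\ov\Z_p$-points of the normal flat scheme $\cS$, and is therefore regular on $\cS$.

On $\ov\cS$ the scheme $\mathcal B$ extends to a semi-abelian scheme. On the generic fiber its Hodge bundle is pulled back from the Baily--Borel compactification of $M'$, which is normal with boundary of codimension at least $2$. Hence $s$ is regular on $\ov\cS_\Q$. By \cite{mp}, Theorem 1, the complement of $\cS$ in $\ov\cS$ is a relative Cartier divisor over $\Z_{(p)}$. Thus $s$ is regular outside a subset of codimension at least $2$, and so on all of $\ov\cS$. As $\ov\cS$ is proper, any lift of $x$ extends to a $\ov\Z_p$-point of it, along which $\mathcal B$ is the connected N\'eron model. This proves the claim.

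Computing $h_F(\mathcal B_x)=4g\,h(L)$ with the section $s$ now gives
\begin{equation*}
c\,h(L)\geq-\langle\log\|\psi(x)\|\rangle,
\end{equation*}
and Proposition \ref{hmp} completes the proof.
\end{proof}

\begin{remark}
The constants can be checked in the excluded case $L=2U$, $f=1$. There $\Phi=-\log(4\pi e^{-\gamma}v_1v_2|\eta(\tau_1)\eta(\tau_2)|^4)$. For two elliptic curves with good reduction, the equality $H=\langle\Phi\rangle$ is the sum of the two classical formulas $h_F(E)=-\frac12\langle\log(4\pi v|\eta(\tau)|^4)\rangle$.
\end{remark}

\section{An Estimate between the Height and a Gaussian Sum}

We keep the notation of Section 3 and assume in addition that $(L,z)$ is transcendental. Then $x$ and its conjugates lie on no special divisor, so $R(\lambda)>0$ for all nonzero rational vectors $\lambda$. Put
\begin{equation*}
\beta(r)=\int_1^\infty e^{-rt}\frac{dt}t,\qquad\varphi(r)=e^r\beta(r)=\int_0^\infty\frac{e^{-t}}{r+t}\,dt.
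\end{equation*}
The function $\varphi$ is decreasing and convex. The goal of this section is the following bound.

\begin{proposition}\label{gauss}
Let
\begin{equation}\label{W}
W_x=\frac{2}{1+D^{-1/2}}\sum_{\lambda\in L_x}e^{-\pi|\lambda|^2}-1.
\end{equation}
Then $H\geq\langle W_x\,\varphi(1+1/W_x)\rangle$.
\end{proposition}

We need two lemmas. Put $s_0=1$ and $s_\mu=(1+\sqrt D)^{-1}$ for $0\neq\mu\in L^\vee/L$.

\begin{lemma}\label{ati}
If a function $F$ on $\uh$ transforms with weight $\kappa$ under $\rho_L$, then $\sum_\mu s_\mu F_\mu(i)=0$.
\end{lemma}

\begin{proof}
We have $F_0(-1/\tau)=\tau^\kappa e(\frac{2-n}8)D^{-1/2}\sum_\mu F_\mu(\tau)$ and $i^\kappa e(\frac{2-n}8)=-1$.
\end{proof}

In what follows $(m,\mu)$ runs over the pairs with $m\in Q(\mu)+\Z$. Since $L$ is maximal, $m=0$ forces $\mu=0$. Let $\delta(m,\mu)$ be $1$ for this pair and $0$ otherwise. Let
\begin{equation*}
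\Xi_{m,\mu}(v)=\Bigl\langle\sum_{\substack{\lambda\in L_x+\mu,\ \lambda\neq0\\Q(\lambda)=m}}\beta(4\pi vR(\lambda))\Bigr\rangle
\end{equation*}
be the mean value of Kudla's Green function \cite{kud}.

\begin{lemma}\label{series}
There are real numbers $a(m,\mu)\geq0$, vanishing for $m\leq0$, such that
\begin{equation*}
F_\mu(\tau)=\sum_m\Bigl(a(m,\mu)+\Xi_{m,\mu}(v)-\delta(m,\mu)(H+\log v)\Bigr)q^m
\end{equation*}
is the Fourier expansion of a smooth function which transforms with weight $\kappa$ under $\rho_L$.
\end{lemma}

\begin{proof}
We use two consequences of Serre duality (\cite{bor99}, Theorem 3.1; see also \cite{bru}, Theorem 1.17). All families of coefficients are understood to be invariant under $\mu\mapsto-\mu$.
\begin{itemize}
\item[(a)] A finitely supported family $(c(-m,\mu))_{m>0}$ is the principal part of some $f\in M^!$ if and only if $\sum c(-m,\mu)d(m,\mu)=0$ for the coefficients $d$ of every cusp form of weight $\kappa$ for $\rho_L$.
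\item[(b)] A family $d(m,\mu)$ that vanishes for $m\ll0$ is the family of coefficients of a weakly holomorphic form of weight $\kappa$ for $\rho_L$ if and only if $\sum c(-m,\mu)d(m,\mu)=0$ for every $f\in M^!$.
\end{itemize}

\emph{Step 1.} Let $\Theta=\langle\Theta(\cdot,x)\rangle$, and let $\partial^-=-2iv^2\partial/\partial\ov\tau$ be the lowering operator. It maps $b(v)q^m$ to $v^2b'(v)q^m$. As in \cite{es} we solve $\partial^-G=-\Theta$. For $v>1$ put
\begin{equation*}
G^\circ_\mu=\Bigl\langle\sum_{\substack{\lambda\in L_x+\mu\\Q(\lambda)<0}}\beta(4\pi vR(\lambda))q^{Q(\lambda)}-\sum_{\substack{\lambda\in L_x+\mu\\Q(\lambda)\geq0}}q^{Q(\lambda)}\int_1^ve^{-4\pi tR(\lambda)}\frac{dt}t\Bigr\rangle.
\end{equation*}
Locally in $\tau$, the terms and their derivatives are bounded by a polynomial in $|\lambda|$ times $e^{-\pi|\lambda|^2}$. So $G^\circ$ is smooth, and $\partial^-G^\circ=-\Theta$. Multiply $G^\circ$ by a smooth function of $v$ which is $0$ for $v\leq2$ and $1$ for $v\geq3$, and extend the product to a function $G^1$ on $\uh$ of weight $\kappa$. Then $\partial^-G^1+\Theta$ vanishes near the cusp.

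The forms of weight $\kappa$ with a pole of order at most $N$ are the sections of a vector bundle on the compactified modular orbifold, and its first cohomology vanishes for large $N$. By Dolbeault's theorem there is thus a smooth $G^2$ of weight $\kappa$, meromorphic near the cusp, with $\partial^-G^2=\partial^-G^1+\Theta$. Then $G=G^1-G^2$ solves our equation. Comparing Fourier coefficients gives
\begin{equation*}
G_\mu=\sum_m\bigl(b(m,\mu)+\Xi_{m,\mu}(v)-\delta(m,\mu)\log v\bigr)q^m
\end{equation*}
with constants $b(m,\mu)$, and by construction these vanish for $m\ll0$.

\emph{Step 2.} For $f\in M^!$ the function $\sum_\mu f_\mu G_\mu$ has weight $2$. By Stokes' theorem,
\begin{equation*}
\int_{\cF\cap\{v\leq Y\}}\sum_\mu f_\mu\Theta_\mu\frac{du\,dv}{v^2}=c(0,0)\log Y-\sum_{m,\mu}c(-m,\mu)\bigl(b(m,\mu)+\Xi_{m,\mu}(Y)\bigr).
\end{equation*}
Each $\Xi_{m,\mu}(Y)$ tends to $0$, and only finitely many $m\geq0$ occur. For $m<0$ we have $R(\lambda)\geq|m|$, hence $\Xi_{m,\mu}(Y)=O(e^{-4\pi|m|(Y-1)})$, while the coefficients of $f$ grow subexponentially. Therefore
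\begin{equation}\label{stokes}
\langle\Phi(x,f)\rangle=-\sum_{m,\mu}c(-m,\mu)b(m,\mu).
\end{equation}

\emph{Step 3.} Let $\mathcal E$ be the real vector space of finitely supported families $(c(-m,\mu))_{m>0}$. Let $\mathcal E_+$ be the cone of non-negative families, and $\mathcal P$ the subspace of principal parts of real forms in $M^!$. By Proposition \ref{lift} the linear form
\begin{equation*}
\ell(f)=c(0,0)H-\langle\Phi(x,f)\rangle
\end{equation*}
is non-negative on effective $f$. If $f$ has no principal part, this applies to both $f$ and $-f$. So $\ell$ is a linear form on $\mathcal P$ which is non-negative on $\mathcal P\cap\mathcal E_+$.

We claim that $\mathcal P+\mathcal E_+=\mathcal E$ (compare \cite{bru17}). By (a), the quotient $\mathcal E/\mathcal P$ is dual to the finite-dimensional space of real cusp forms. If the convex cone $\mathcal E_+$ did not map onto it, its image would lie in a half-space. This would give a nonzero cusp form with non-negative coefficients, contradicting Lemma \ref{ati}.

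By the extension theorem of M.~Riesz, $\ell$ now extends to a linear form on $\mathcal E$ which is non-negative on $\mathcal E_+$. In other words, there are $a(m,\mu)\geq0$ with $\ell(f)=\sum_{m>0,\mu}c(-m,\mu)a(m,\mu)$. Together with \eqref{stokes} this says that
\begin{equation*}
\sum_{m,\mu}c(-m,\mu)\bigl(a(m,\mu)-b(m,\mu)-\delta(m,\mu)H\bigr)=0
\end{equation*}
for all real $f\in M^!$, and hence for all $f\in M^!$. By (b), the numbers $a-b-\delta H$ are the coefficients of a weakly holomorphic form of weight $\kappa$. Adding it to $G$ gives $F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gauss}]
For $\lambda\in L_x+\mu$ put $w_\lambda=s_\mu e^{-\pi|\lambda|^2}$ and $r_\lambda=4\pi R(\lambda)$. We apply Lemma \ref{ati} to the function of Lemma \ref{series}. Apart from $-H$, all terms of the Fourier series at $\tau=i$ are non-negative. Dropping those with $a(m,\mu)$ gives
\begin{equation}\label{positive}
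H\geq\Bigl\langle\sum_{0\neq\lambda\in L_x^\vee}w_\lambda\,\varphi(r_\lambda)\Bigr\rangle.
\end{equation}

Let $\phi$ be a Schwartz function of $\lambda$ which depends only on $|\lambda|$ and $R(\lambda)$. The Euclidean dual of $L_x$ is the image of $L_x^\vee$ under the isometry which is $-1$ on $z_x$ and $1$ on $z_x^\perp$. Hence Poisson summation gives
\begin{equation*}
(1+D^{-1/2})\sum_\mu s_\mu\sum_{L_x+\mu}\phi=\sum_{L_x}\phi+D^{-1/2}\sum_{L_x^\vee}\phi=\sum_{L_x}(\phi+\hat\phi).
\end{equation*}
The function $e^{-\pi|\lambda|^2}$ is its own Fourier transform. Since $z_x$ has dimension $2$ and $r_\lambda=2\pi|\lambda_-|^2$, the function $(1-r_\lambda)e^{-\pi|\lambda|^2}$ is the negative of its Fourier transform. Removing the term $\lambda=0$ we find
\begin{equation*}
\sum_{\lambda\neq0}w_\lambda=W_x,\qquad\sum_{\lambda\neq0}w_\lambda r_\lambda=1+W_x.
\end{equation*}
The proposition follows from \eqref{positive} and Jensen's inequality.
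\end{proof}

\section{Proof of Theorem \ref{main}}

The idea is that $W_x$ is close to $1$ or larger when $D$ is large, and cannot be small when the rank is large. We need only a modest lower bound for it.

\begin{remark}\label{threshold}
Expanding $\int_0^\infty(t^2-4t+2)^2(r+t)^{-1}e^{-t}dt\geq0$ gives
\begin{equation*}
\varphi(r)\geq\frac{r+3}{r^2+4r+2}.
\end{equation*}
The function $W\varphi(1+1/W)$ is increasing. So if $W_x\geq0.46$ at all conjugates of $x$, then Proposition \ref{gauss} gives $H\geq0.46\,\varphi(3.174)>0.1146$. As $\log4\pi+\gamma<3.1083$, this implies $h(L)>-1.497$.
\end{remark}

We divide the rest of the proof into three lemmas.

\begin{lemma}\label{lp}
Let $d\geq1$ be an integer, $\nu=d/2$, and
\begin{equation*}
t_0=\tfrac12\left(3(\nu+2)+\sqrt{(\nu+2)(\nu+10)}\right).
\end{equation*}
Every Euclidean lattice $\Lambda$ of rank at least $d$ and covolume $\sqrt D\geq1$ satisfies
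\begin{equation*}
\sum_{\lambda\in\Lambda}e^{-\pi|\lambda|^2}\geq1+\frac{\nu}{t_0-\nu}\exp\left(-\tfrac12t_0(D^{1/d}-1)\right).
\end{equation*}
\end{lemma}

\begin{lemma}\label{list}
Let $L$ be a non-split lattice of signature $(n,2)$ such that
\begin{equation}\label{range}
D\leq3,\ n\leq7\qquad\text{or}\qquad D\leq5,\ n\leq4\qquad\text{or}\qquad D\leq7,\ n\leq2.
\end{equation}
Then $L$ is isomorphic to one of the following:
\begin{itemize}
\item[(i)] $2U\oplus K$ with $K=A_1$, $2A_1$ or $A_2$;
\item[(ii)] the orthogonal complement of a vector $\lambda$ with $Q(\lambda)=2$ in $2U\oplus2A_1$;
\item[(iii)] the orthogonal complement of a vector $\lambda$ with $Q(\lambda)=5$ in $2U\oplus A_1$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{three}
Let $L=2U\oplus K$ with $K=A_1$, $2A_1$ or $A_2$, and let $m_0=\frac14$, $\frac14$ or $\frac13$ respectively. Suppose that $A_L$ is defined over $\Qb$ and that no $\lambda\in L^\vee$ with $Q(\lambda)=m_0$ is orthogonal to $z$. Then $h(L)>-1.497$.
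\end{lemma}

We first deduce the results of the introduction from these lemmas.

\begin{proof}[Proof of Theorem \ref{main}]
Choose a maximal lattice $L$ with $T\subset L\subset T_\Q$. Then $(L,z)$ is transcendental, and $h(T)\geq h(L)$ by Proposition \ref{basic} (ii).

(i) If $D\geq8$, then $W_x\geq2/(1+8^{-1/2})-1>0.47$. For smaller $D$ we insert Lemma \ref{lp} into \eqref{W}. This gives the following lower bounds, valid for $n+2\geq d$.
\begin{equation*}
\begin{array}{c|ccccccc}
D&1&2&3&4&5&6&7\\\hline
d&10&10&10&7&7&5&5\\
W_x>&0.470&0.486&0.508&0.463&0.487&0.466&0.488
\end{array}
\end{equation*}
By Remark \ref{threshold} we are done unless \eqref{range} holds. In that case Lemma \ref{list} embeds $L$ primitively into one of the lattices of Lemma \ref{three}, which has the same height. The rational vectors orthogonal to $z$ are zero in case (i) of Lemma \ref{list}, and are the multiples of $\lambda$ in the other two cases. The equations $2r^2=\frac14$ and $5r^2=\frac14$ have no rational solution, so Lemma \ref{three} applies.

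(ii) If $T$ is split, then $L$ is contained in a maximal lattice of $(2U)_\Q$. This lattice is unimodular, hence isomorphic to $2U$, and $L$ is primitive in it by maximality. Now apply Proposition \ref{basic}.

(iii) Suppose that $h(T)<\hmin+h_1$. By (i), $T$ is split. By Theorem \ref{ell} both curves in (ii) are $E_0$, so $L$ is the transcendental lattice $A_2(-1)$ of $E_0^2$. In particular $T$ has rank $2$ and itself embeds primitively into $2U$. The same argument therefore applies to $T$ and gives $T\cong A_2(-1)$. For this lattice the even Clifford algebra is $\Z[e(\frac13)]$, and $C(T)$ is free of rank $2$ over it. Hence $A_T\cong E_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{k3} and Corollary \ref{ks}]
By \eqref{hX}, the inequalities for K3 surfaces follow from Theorem \ref{main}, since $X_3$ is the only K3 surface with $T_X\cong A_2(-1)$. For any elliptic curves $E,E'$ over $\Qb$, Shioda and Inose \cite{si} construct a K3 surface over $\Qb$ with the same transcendental Hodge lattice as $E\times E'$. Its height is $h_F(E)+h_F(E')$, and $E_0\times E_1$ gives the value $\hmin+h_1$.

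A Kuga--Satake variety is a power of $A_T$, where $T$ is the smallest primitive sublattice with $z\subset T_\R$. This proves the first case of the corollary. If $B$ is an abelian surface with $h_F(B)<\hmin+h_1$, then Proposition \ref{basic} and Theorem \ref{main} show that $B$ is a direct factor of a power of $E_0$. Since $\End E_0$ is a principal ideal domain, $B\cong E_0^2$.
\end{proof}

We now prove Lemmas \ref{lp} and \ref{list}. The first is an explicit case of the linear programming bound of Cohn and Kumar (\cite{ck}, \S9).

\begin{proof}[Proof of Lemma \ref{lp}]
For $\xi\in\R^d$ write $t=2\pi|\xi|^2$. For a polynomial $P$, define $\hat P$ so that $\hat P(t)e^{-t/2}$ is the Fourier transform of $P(t)e^{-t/2}$ on $\R^d$. The Laguerre polynomial $L_j^{(\nu-1)}$ has eigenvalue $(-1)^j$. Hence $1$ and $t^2-2(\nu+1)t$ are fixed, while $t-\nu$ and
\begin{equation*}
P_3=t\bigl(t^2-3(\nu+2)t+2(\nu+1)(\nu+2)\bigr)=t(t-t_0)(t-t_0+s)
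\end{equation*}
change sign; here $s=\sqrt{(\nu+2)(\nu+10)}$. Put $\chi=(t-t_0)^2(t+s)=P_3-t_0s(t-t_0)$ and $\chi_0=(t-t_0)^2$. Then
\begin{equation*}
\hat\chi=2t_0s(t_0-\nu)-\chi,\qquad\hat\chi_0=\chi_0+4(t_0-\nu-1)(t-\nu).
\end{equation*}
Define
\begin{equation*}
a=\frac{D^{1/d}-1}2,\qquad\ell_0=\frac{2t_0s(t_0-\nu)}{1+a(t_0-\nu)},\qquad b=\frac{a\ell_0}{4(t_0-\nu-1)}.
\end{equation*}
We have $0\leq b\leq s$, because $a\ell_0<2t_0s$ and $t_0\geq2\nu+2$. So $P=\chi-b\chi_0$ is non-negative for $t\geq0$, and there
\begin{equation*}
\hat P(t)=\ell_0\bigl(1-a(t-t_0)\bigr)-(t-t_0)^2(t+s+b)\leq\ell_0e^{-a(t-t_0)}.
\end{equation*}
Moreover $P(0)-\hat P(0)=2t_0^2s-\ell_0(1+at_0)=\ell_0\nu/(t_0-\nu)$.

Choose orthonormal coordinates and multiply the first $d$ of them by $D^{-1/(2d)}$. This maps $\Lambda$ to a lattice $\Lambda'$ of covolume $1$. For a vector $\lambda'$ let $t(\lambda')$ be $2\pi$ times the sum of the squares of its first $d$ coordinates. If $\lambda'$ is the image of $\lambda$, then $\pi|\lambda|^2=\pi|\lambda'|^2+at(\lambda')$. Poisson summation and $P\geq0$ give
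\begin{equation*}
P(0)\leq\sum_{\lambda'\in\Lambda'}\hat P(t(\lambda'))e^{-\pi|\lambda'|^2}\leq\hat P(0)+\ell_0e^{at_0}\sum_{0\neq\lambda\in\Lambda}e^{-\pi|\lambda|^2}.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Lemma \ref{list}]
First let $n\geq3$. By Milgram's formula the discriminant form of $L$ has signature $n-2$ modulo $8$. The finite quadratic forms of order $1$, $2$, $3$ and $5$ are determined by their order and signature, and the possible signatures are $\{0\}$, $\{\pm1\}$, $\{\pm2\}$ and $\{0,4\}$ respectively. In order $4$, the only forms of signature $1$ and $2$ are those of $\langle4\rangle$ and $2A_1$. By \cite{nik}, Corollary 1.13.3, it follows that $L\cong2U\oplus K$ with $K=A_1$, $A_2$, $\langle4\rangle$ or $2A_1$. The lattice $\langle4\rangle$ is the orthogonal complement of $(1,-1)$ in $2A_1$.

Lattices with $n=0$ are split. If $n=1$, then $L$ can be anisotropic only at primes dividing $D/2\leq3$, and the number of such primes is even. So $L$ is isotropic and hence split.

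If $n=2$, then $D\equiv0,1\bmod4$. For $D=1,4$ the space $L_\Q$ is similar to the norm form of a quaternion algebra which is unramified outside $2$, hence everywhere, so $L$ is split. For $D=5$ the discriminant form has signature $0$ and therefore contains a class $\mu$ with $Q(\mu)\equiv-\frac15$. Let $Q(\lambda)=5$ and adjoin $\mu+\lambda/5$ to $L\oplus\Z\lambda$. The result is a lattice of signature $(3,2)$ and discriminant $2$ in which $L=\lambda^\perp$. By the first paragraph it is $2U\oplus A_1$.
\end{proof}

\section{The Three Exceptional Lattices}

It remains to prove Lemma \ref{three}. We apply Proposition \ref{lift} to a single Borcherds product, which is also an additive lift. We bound its Petersson norm at a maximum, where the vanishing of a derivative removes the second Fourier--Jacobi term.

Let $\vartheta(\tau,\zeta)=\sum_{m\in\Z}(-1)^mq^{(m+1/2)^2/2}e((m+\frac12)\zeta)$ and $\vartheta_j=\vartheta(\tau,\zeta_j)$. We use the following models of $K$, and Jacobi forms $\phi$ of weight $k$ and index $t$.
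\begin{equation*}
\begin{array}{c|c|c|c|c|c}
K&\text{model}&Q(\zeta)&\phi&k&t\\\hline
A_1&\Z&\zeta_1^2&\eta^9\vartheta_1&5&1/2\\
2A_1&\Z^2&\zeta_1^2+\zeta_2^2&\eta^6\vartheta_1\vartheta_2&4&1/2\\
A_2&\{\zeta\in\Z^3:\sum\zeta_j=0\}&\frac12\sum\zeta_j^2&\eta^{15}\vartheta_1\vartheta_2\vartheta_3&9&1
\end{array}
\end{equation*}
The negative planes of $L=2U\oplus K$ correspond to the points $(\tau,\zeta,\tau')\in\uh\times K_\C\times\uh$ with
\begin{equation*}
y:=\im\tau'-Q(\im\zeta)/v>0.
\end{equation*}

\begin{proposition}[Gritsenko \cite{gri}, \S\S4--5; for $A_1$ see also \cite{gn}]\label{grit}
The additive lift of $\phi$ has the form $\Psi=\sum_{j\geq0}\Psi_j$, where for $m=1+j/t$
\begin{equation*}
\Psi_j=\frac{e(tm\tau')}m\sum_{\substack{ad=m\\0\leq b<d}}\epsilon_a\,a^k\,\phi\Bigl(\frac{a\tau+b/t}d,a\zeta\Bigr),\qquad|\epsilon_a|=1.
\end{equation*}
It is a modular form of weight $k$, with a character of finite order, for the stable orthogonal group $\Gamma$ of $L$. Up to a constant of absolute value $1$, it is the Borcherds product of the form $f\in M^!$ whose principal part is $q^{-m_0}$ in the components with $Q(\mu)\equiv m_0$ and zero in the others. This form has $c(0,0)=2k$.
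\end{proposition}

The function $N=(vy)^{k/2}|\Psi|$ is $\Gamma$-invariant, and \cite{bor98}, Theorem 13.3, gives
\begin{equation*}
\Phi(\,\cdot\,,f)=-4\log N-2k(\log4\pi-\gamma).
\end{equation*}
The lattice $L$ is maximal and alone in its genus. The form $f$ has negative weight, so it is determined by its principal part and is invariant under the isometries of $L^\vee/L$. The formula therefore applies at every conjugate of $x$, and Proposition \ref{lift} yields
\begin{equation}\label{supbound}
h(L)\geq-\log4\pi-\tfrac1k\log\sup N.
\end{equation}

We begin with $\phi$. The norms
\begin{equation*}
\|\phi\|=v^{k/2}e^{-2\pi tQ(\im\zeta)/v}|\phi|,\qquad B_j=v\,e^{-\pi(\im\zeta_j)^2/v}|\eta^3\vartheta_j|
\end{equation*}
are invariant under the Jacobi group. The function $v|\eta|^4$ is maximal at $e(\frac13)$ \cite{del,lob}, so $v^{3/2}|\eta|^6\leq(e^{-2\hmin}/4\pi)^{3/2}<0.2122$. In the three cases we thus have
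\begin{equation}\label{blocks}
\|\phi\|\leq0.2122\,B_1,\qquad\|\phi\|=B_1B_2,\qquad\|\phi\|\leq0.2122\,B_1B_2B_3.
\end{equation}

\begin{lemma}\label{theta}
Let $\tau\in\cF$.
\begin{itemize}
\item[(i)] We have $B_j\leq0.503$.
\item[(ii)] If $|u|\leq\frac14$, then $B_j\leq0.4966$.
\item[(iii)] If $v\leq0.9$ and $\zeta_1+\zeta_2+\zeta_3=0$, then $B_1B_2B_3\leq0.4921^3$.
\end{itemize}
\end{lemma}

\begin{proof}
Jacobi's identity $\eta^3=q^{1/8}(1-3q+5q^3-\dots)$ and $|q|\leq e^{-\pi\sqrt3}$ give $|\eta|^3\leq1.01301\,e^{-\pi v/4}$. If $|u|\leq\frac14$, then $\re q\geq0$ and the constant can be lowered to $1.0001$. With $w_j=\im\zeta_j/v$ we have
\begin{equation}\label{thetabound}
e^{-\pi vw_j^2}|\vartheta_j|\leq\sum_me^{-\pi v(m+1/2+w_j)^2}=v^{-1/2}\sum_m(-1)^me^{-\pi m^2/v}\cos(2\pi mw_j).
\end{equation}
This is largest for $w_j=\frac12$, where it is at most $1.00004\,(1+2e^{-\pi v})$. So (i) and (ii) follow once we show that
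\begin{equation*}
G(v)=ve^{-\pi v/4}(1+2e^{-\pi v})\leq0.4965\qquad\text{for }v\geq\tfrac{\sqrt3}2.
\end{equation*}
We have $G'/G=(G_1-2\pi)/(e^{\pi v}+2)$ with $G_1=(e^{\pi v}+2)(1/v-\pi/4)$. The function $G_1$ decreases as long as it is positive, because $v(1-\pi v/4)\leq1/\pi$. Moreover $G_1(\frac{\sqrt3}2)<6.35$ and $G_1(0.9)<2\pi$. Hence $G'/G<0.004$ on $[\frac{\sqrt3}2,0.9]$, and $G$ decreases from there on. Since $G(\frac{\sqrt3}2)<0.49643$, the claim follows.

In (iii) we have $\sum w_j=0$, which implies $\sum\cos(2\pi w_j)\geq-\frac32$. So the mean over $j$ of the right side of \eqref{thetabound} is at most $1.0305\,v^{-1/2}$. As $v^{1/2}e^{-\pi v/4}\leq0.4714$, the arithmetic mean of the $B_j$ is at most $0.4921$.
\end{proof}

Up to a constant, $1/y$ is the covolume of a fixed isotropic plane of $L$ for the norm $|\cdot|$. Therefore $y$ attains a maximum on each $\Gamma$-orbit. The Jacobi group preserves $y$. So each orbit contains a point at which $y$ is maximal and $\tau\in\cF$; we call such a point \emph{reduced}.

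\begin{lemma}\label{reduced}
At a reduced point we have $y\geq\frac34v$, $y\geq\frac12v$ and $y\geq\frac23v$ for $K=A_1$, $2A_1$ and $A_2$ respectively. For $K=2A_1$ we also have $y\geq\frac12$, and $y<0.52$ implies $|u|<\frac14$.
\end{lemma}

\begin{proof}
Write $\zeta=w\tau+w'$ with $w,w'\in K_\R$, and put $Q_0(w)=\min_{\ell\in K}Q(w+\ell)$. The exchange of $\tau$ and $\tau'$ belongs to $\Gamma$ and replaces $y$ by $vy/(y+vQ(w))$. We may first translate $w$ by $K$. So at every point with maximal $y$ we have
\begin{equation}\label{swap}
y\geq v(1-Q_0(w)).
\end{equation}
The maximum of $Q_0$ is $\frac14$, $\frac12$ and $\frac13$ respectively, which proves the first statement.

Now let $K=2A_1$ and $y<0.52$, so that $v<1.04$. Apply \eqref{swap} after a matrix in $\SL_2(\Z)$ with lower row $(c,d)$. This gives
\begin{equation*}
y\,|c\tau+d|^2/v\geq1-Q_0(dw-cw').
\end{equation*}
We add these inequalities for $(c,d)=(0,1)$, $(1,0)$ and $(1,\pm1)$, with the sign opposite to that of $u$. For real $\alpha,\alpha'$, the distances of $\alpha$, $\alpha'$ and $\alpha\pm\alpha'$ to $\Z$ are at most $\frac12$ and have sum at most $1$, so their squares have sum at most $\frac12$. Hence the three values of $Q_0$ add up to at most $1$, and
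\begin{equation*}
y\geq\frac v{1-|u|+u^2+v^2}.
\end{equation*}
If $|u|\geq\frac14$, the right side is at least $v/(\frac{13}{16}+v^2)>0.54$, which is impossible. So $|u|<\frac14$. If $v\geq1$, then $y\geq\frac12v\geq\frac12$. If $v<1$, then $1-v\leq u^2$ and $(1-v)^2-|u|+u^2\leq0$, which again gives $y\geq\frac12$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{three}]
Let $S$ be an upper bound for $\|\phi\|$. Estimating each term in Proposition \ref{grit} gives
\begin{equation}\label{hecke}
(vy)^{k/2}|\Psi_j|\leq S\,\sigma_1(m)\,m^{k/2-1}y^{k/2}e^{-2\pi(t+j)y},\qquad m=1+j/t,
\end{equation}
where $\sigma_1(m)$ is the sum of the divisors of $m$. So $N$ tends to $0$ as $y\to\infty$. By Lemma \ref{reduced}, the reduced points with bounded $y$ lie in a compact set modulo $\Gamma$. Hence $N$ attains its maximum at a reduced point, which we now fix.

At this point the derivatives of $\log N$ with respect to $\re\tau'$ and $\im\tau'$ vanish. This means that $\sum_j\bigl(2\pi(t+j)y-\frac k2\bigr)\Psi_j=0$, or equivalently
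\begin{equation*}
\bigl(2\pi(1+t)y-\tfrac k2\bigr)\Psi=2\pi y\sum_{j\geq0}(1-j)\Psi_j.
\end{equation*}
The term $j=1$ has disappeared, and the factor on the left is positive by Lemma \ref{reduced}. Let $S_0$ be an upper bound for $\|\phi\|$ at our point. With \eqref{hecke} we obtain
\begin{equation}\label{final}
\sup N\leq P(y)\bigl(S_0+S\,\eps(y)\bigr),
\end{equation}
where
\begin{equation*}
P(y)=\frac{2\pi y^{1+k/2}e^{-2\pi ty}}{2\pi(1+t)y-k/2},\qquad\eps(y)=\sum_{j\geq2}(j-1)\sigma_1(m)m^{k/2-1}e^{-2\pi jy}.
\end{equation*}
Clearly $\eps$ is decreasing. So is $P$ wherever its denominator is positive. Indeed,
\begin{equation*}
\frac{yP'(y)}{P(y)}=\frac k2-2\pi ty-\frac{k/2}{2\pi(1+t)y-k/2},
\end{equation*}
and in all three cases
\begin{equation*}
\bigl(\tfrac k2-2\pi ty\bigr)\bigl(2\pi(1+t)y-\tfrac k2\bigr)\leq\frac{k^2}{16t(1+t)}<\frac k2.
\end{equation*}

By Lemma \ref{reduced}, $y$ lies in one of the ranges in the table below. In the third row we have $|u|<\frac14$, and in the fifth row $v<0.9$. The values of $S$ and $S_0$ come from \eqref{blocks} and Lemma \ref{theta}. The functions $P$ and $\eps$ are evaluated at the left endpoint of the range; the terms of $\eps$ with $j\geq8$ contribute less than $10^{-6}$, as one sees from $\sigma_1(m)\leq m^2$. All entries are rounded up, and the last column is the bound \eqref{final}.
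\begin{equation*}
\begin{array}{c|c|c|c|c|c|c}
K&y&S&S_0&P&\eps&\sup N\\\hline
A_1&[0.649,\infty)&0.1068&0.1068&0.0499&0.0209&0.00545\\
2A_1&[0.52,\infty)&0.2531&0.2531&0.0595&0.0506&0.01583\\
2A_1&[0.5,0.52)&0.2531&0.2467&0.0602&0.0664&0.01587\\
A_2&[0.6,\infty)&0.02701&0.02701&0.00288&0.124&8.75\cdot10^{-5}\\
A_2&[0.577,0.6)&0.02701&0.02529&0.00296&0.170&8.85\cdot10^{-5}
\end{array}
\end{equation*}
For $k=5$, $4$ and $9$, the number $(e^{1.497}/4\pi)^k$ exceeds $0.00568$, $0.01598$ and $9.08\cdot10^{-5}$ respectively. So $\sup N<(e^{1.497}/4\pi)^k$ in every case, and \eqref{supbound} gives $h(L)>-1.497$.
\end{proof}

\end{document}
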